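\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb}

\newcommand{\F}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sC}{\mathsf C}
\newcommand{\sK}{\mathsf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sym}[1]{\mathfrak S_{#1}}
\newcommand{\SF}[1]{\mathbb S_{#1}}
\newcommand{\ext}{\bigwedge\nolimits}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
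\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[A complete invariant of the Johnson cokernel]{Braid Lie algebras and a complete invariant of the Johnson cokernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that doubling a strand in the braid Lie algebra of a surface defines an invariant $\Psi$ of the cokernel of the Johnson homomorphism. In genus $g\geq 5$ and degree $2\leq s\leq 4g-3$, it is an isomorphism from the cokernel onto the solution space of explicit linear equations. The rank $n$ part of $\Psi$ takes values in $V\otimes T(V)^{\otimes n}$. For every $n$ we construct an infinite family of obstructions which are seen in rank $n$ and by no invariant of smaller rank.
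\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma_{g,1}$ be a genus $g$ surface with one boundary component, let $\F$ be a field of characteristic $0$, and let $V=H_1(\Sigma_{g,1};\F)$, with intersection form $\la\cdot,\cdot\ra$. The mapping class group is filtered by its action on the nilpotent quotients of $\pi_1(\Sigma_{g,1})$. The Johnson homomorphism $\tau$ embeds the degree $s$ part $\sJ_s$ of the associated graded Lie algebra over $\F$ in
$$
\sD_s=\ker\bigl(V\otimes \sL_{s+1}(V)\xrightarrow{[\,,\,]}\sL_{s+2}(V)\bigr),
$$
where $\sL(V)$ is the free Lie algebra. The quotient $\sC_s=\sD_s/\tau\sJ_s$ is the \emph{Johnson cokernel}. Hain~\cite{Ha} proved that for $g\geq 3$ the image of $\tau$ is the Lie subalgebra $\fm\subset\bigoplus_s\sD_s$ generated by $\sD_1=\ext^3V$. This gives generators for the image, and one would like to have equations for it as well.

Equations are usually produced by contracting pairs of vectors. Let us call a linear map $\sD_s\to P(V)$ an \emph{invariant of rank $n$} if $P$ is a homogeneous polynomial functor of degree $s+2-2n$, the map is natural for symplectic embeddings of $V$, and it vanishes on $\tau\sJ_s$ for large $g$. The tensor algebra $T(V)$ acts on $T(V)^{\otimes n}$ by conjugation, a vector $v$ acting by
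$$
v\circledast(h_1\otimes\cdots\otimes h_n)=\sum_i h_1\otimes\cdots\otimes(vh_i-h_iv)\otimes\cdots\otimes h_n .
$$
Write $\overline{T(V)^{\otimes n}}$ for the coinvariants. Conant and Kassabov~\cite[Theorem 1.1]{CK} constructed, for $n\geq2$, invariants of rank $n$ with values in $H^{2n-3}(\Out(F_n);\overline{T(V)^{\otimes n}})$, and showed that for large $g$ they reach every $[\lambda]_{\SP}\subset[\lambda]_{\GL}$ in the target. In this paper we construct an invariant which detects the whole cokernel, and we determine its image.

Let $\fp(k)$ be the braid Lie algebra of $\Sigma_{g,1}$ on $k$ strands. It has generators $v^i$ ($v\in V$) of weight $1$ and $t_{ij}$ of weight $2$, with $[v^i,w^j]=\la v,w\ra t_{ij}$ for $i\neq j$; see section~\ref{sec:braid}. As usual, superscripts indicate how strands are placed and doubled. Thus for $f\in\sL(V)=\fp(1)$, the element $f^{12}$ is obtained by substituting $v^1+v^2$ for each $v$. The ideal $\fn\subset\fp(2)$ generated by $t_{12}$ is the free Lie algebra on the vector space $T(V)$. Define
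$$
\psi(f)=f^{12}-f^1-f^2\in\fn,\qquad \Psi=\mathrm{Id}\otimes\psi\colon\sD_s\to V\otimes\fn .
$$
Fix a basis $\{w_k\}$ of $V$. Let $\sK_s$ be the space of tensors $\sum_k w_k\otimes\phi_k$, with $\phi_k\in\fn$ of weight $s+1$, such that each $\phi=\phi_k$ satisfies
\begin{equation}\label{K1}\tag{K1}
\phi^{1,2}=\phi^{2,1},\qquad \phi^{12,3}+\phi^{1,2}=\phi^{1,23}+\phi^{2,3},
\end{equation}
and such that $\xi=\sum_k[w_k^{12},\phi_k]$ satisfies
\begin{equation}\label{K2}\tag{K2}
\xi\in[\fn,\fn],\qquad \xi^{1,23}-\xi^{1,2}-\xi^{1,3}+\sum_k[w_k^1,\phi_k^{2,3}]=0 .
\end{equation}
The space $\sK_s$ does not depend on the basis. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For $g\geq5$ and $2\leq s\leq 4g-3$, the sequence
$$
0\longrightarrow\sJ_s\overset{\tau}{\longrightarrow}\sD_s\overset{\Psi}{\longrightarrow}\sK_s\longrightarrow0
$$
is exact. Thus $\sC_s\cong\sK_s$, and $\sum w_k\otimes f_k\in\sD_s$ lies in the image of the Johnson homomorphism if and only if $f_k^{12}=f_k^1+f_k^2$ for all $k$.
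\end{theorem}

The decomposition $\fn=\bigoplus_n\sL_n(T(V))$ splits $\Psi$ into invariants $\Psi_n\colon\sC_s\to V\otimes T(V)^{\otimes n}$ of rank $n$. Let $\sC^{(n)}_s$ be the common kernel of $\Psi_1,\ldots,\Psi_{n-1}$. Let $Z_n(V)\subset\sL_n(T(V))$ be the space of solutions of \eqref{K1} when the form on $V$ is replaced by zero, and consider the $\GL(V)$-module
$$
\Theta_n(V)=\ker\bigl(V\otimes Z_n(V)\overset{\circledast}{\longrightarrow}T(V)^{\otimes n}\bigr).
$$

\begin{theorem}\label{thm:rank}
Let $g$ and $s$ be as in Theorem~\ref{thm:main} and let $n\geq1$.
\begin{enumerate}
\item $\Psi_n$ embeds $\sC_s^{(n)}/\sC_s^{(n+1)}$ in $\Theta_n(V)$. The image contains each $[\lambda]_{\SP}\subset[\lambda]_{\GL}\subset\Theta_n(V)$ with $|\lambda|=s+2-2n$.
\item Every invariant of rank less than $n$ vanishes on $\sC_s^{(n)}$.
\end{enumerate}
\end{theorem}

For arbitrary $g\geq3$ and $s\geq 2$, Theorem~\ref{thm:main} and the naturality of $\Psi$ show that its kernel on $\sC_s$ consists exactly of the classes which die after adding enough handles. We do not know whether such classes exist, or whether the bound $4g-3$ is optimal.

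\subsection{Comparison to known invariants}
The traces of Morita~\cite{Mo} and Enomoto--Satoh~\cite{ES} have rank $1$. The invariants of~\cite{CK} are quotients of Conant's trace $\Tr^C$~\cite{C}. Their coefficient module is the cokernel of $\circledast\colon V\otimes T(V)^{\otimes n}\to T(V)^{\otimes n}$, whereas $\Theta_n(V)$ lies in the kernel of this map. By Theorem~\ref{thm:main} all of these invariants factor through $\Psi$. Corollary~\ref{cor:missed} gives an infinite family that is detected by $\Psi$ and by none of the invariants of~\cite{ES,CK}.

Conant~\cite{C2} later refined $\Tr^C$ to a stably injective map, whose targets are defined by dividing out iterated brackets of degree one elements. Kuno and Sato~\cite{KS} gave a presentation of the rank $2$ target, and used it to detect the degree $6$ classes that Morita, Sakasai and Suzuki had found in the kernel of the Enomoto--Satoh trace. They also showed that the rank $2$ part of $\Tr^C$ factors through that trace.

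The closest earlier work is that of Naef and Willwacher~\cite{NW}, which builds on Felder--Naef--Willwacher~\cite{FNW}; see also Kupers and Randal-Williams~\cite{KRW}. For $g\geq3s$ they identify $\sC_s$ with a graph cohomology group, compute its character, and show that $\tau\sJ_s$ is the common kernel of a sequence of higher Enomoto--Satoh traces. These are differentials in a spectral sequence, each defined on the kernel of the previous one, and they are shown there to be nonzero in loop orders $1$ and $2$. We use the same graph complex and the same filtration. What is new is the single closed formula $\Psi$, the equations for its image, the range $s\leq4g-3$ in place of $s\leq g/3$, and nonvanishing in every loop order. Note that our range includes degrees in which the $\SP$-decomposition of $\sD_s$ has not yet stabilized.

Several of our tools are borrowed. Testing derivations against braid Lie algebras goes back to Ihara~\cite{I} and Drinfeld~\cite{D}, and Felder~\cite{F2} described the degree zero graph cohomology of closed surfaces in such terms. Section~\ref{sec:graph} adapts arguments of \v Severa--Willwacher~\cite{SW} and Willwacher~\cite{W} from genus $0$. The use of Kostant's theorem in section~\ref{sec:vanishing} is a form of the computation of the homology of Littlewood complexes by Sam, Snowden and Weyman~\cite{SSW}.

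\subsection{Explicit classes in every rank}
Morita's trace detects $[m]_{\SP}\subset\sC_m$ for odd $m\geq3$. In section~\ref{sec:computations} we find a similar family in each rank.

\begin{theorem}\label{thm:families}
For $n\geq1$ and odd $m\geq2n+3$ we have $[m]_{\GL}\subset\Theta_n(V)$. Hence, if $g\geq 5$ and $s=m+2n-2\leq4g-3$, then
$$
[m]_{\SP}\subset\sC^{(n)}_{s}/\sC^{(n+1)}_{s}.
$$
In particular, no family of invariants of bounded rank detects the stable Johnson cokernel.
\end{theorem}

As a byproduct, the moduli space of curves of genus $n$ with $m\geq2n+3$ marked points has nonzero rational cohomology in its virtual cohomological dimension (Corollary~\ref{cor:moduli}).

\section{Braid Lie algebras}\label{sec:braid}
In this section and the next, the skew form on $V$ is allowed to be degenerate.

\begin{definition}
For a finite set $I$, let $\fp(I)$ be the Lie algebra generated by symbols $v^i$, linear in $v\in V$, and $t_{ij}=t_{ji}$ for $i\neq j$, with relations
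$$
[v^i,w^j]=\la v,w\ra t_{ij},\qquad [v^i+v^j,t_{ij}]=[v^k,t_{ij}]=[t_{ik}+t_{jk},t_{ij}]=[t_{kl},t_{ij}]=0
$$
for distinct $i,j,k,l\in I$. We write $\fp(k)$ when $I=\{1,\ldots,k\}$. Let $F^n\fp(I)$ be the span of the Lie monomials containing at least $n$ letters $t_{ij}$. Let $\fp^0(I)$ be the Lie algebra defined in the same way with the zero form. It is graded by the number of letters $t_{ij}$.
\end{definition}

The following facts are of a standard kind. Their proof is included in that of Theorem~\ref{thm:external}.

\begin{proposition}\label{prop:free}
For $i\in I$, the kernel of $\fp(I)\to\fp(I\setminus i)$ is the free Lie algebra on $V^i\oplus\bigoplus_j\F t_{ij}$. The natural map $\fp^0(I)\to\gr_F\fp(I)$ is an isomorphism.
\end{proposition}

Put $t=t_{12}$. It follows that $\fn=F^1\fp(2)$ is the ideal generated by $t$ in $\sL(V^1\oplus\F t)$. By Lazard elimination it is the free Lie algebra on the space of elements
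$$
(v_1\cdots v_k)\cdot t=\ad(v_1^1)\cdots\ad(v_k^1)\,t,
$$
which we identify with $T(V)$. We have $F^n\fp(2)=\bigoplus_{k\geq n}\sL_k(T(V))$ for $n\geq1$.

To compute in $\fp(2)$ one only needs to know that $\ad(v^2)$ acts on $\sL(V^1\oplus\F t)$ as the derivation $w^1\mapsto\la v,w\ra t$, $t\mapsto[t,v^1]$. In $\fp^0(2)$ this gives $[v^2,h\cdot t]=-(hv)\cdot t$. Hence, with $S$ the antipode of $T(V)$,
\begin{equation}\label{eq:hopf}
[v^1+v^2,\phi]=v\circledast\phi,\qquad (h\cdot t)^{2,1}=S(h)\cdot t\qquad\text{in }\fp^0(2).
\end{equation}

For disjoint subsets $A,B\subset I$ there are Lie homomorphisms $f\mapsto f^A$ on $\fp(1)$ and $\phi\mapsto\phi^{A,B}$ on $\fp(2)$, with values in $\fp(I)$. The first sends $v$ to $v^A=\sum_{i\in A}v^i$. The second sends $v^1$, $v^2$, $t$ to $v^A$, $v^B$, $\sum_{i\in A,j\in B}t_{ij}$. By the relations, $t_{12}$ commutes with every $f^{12}$ and every $\phi^{12,3}$.

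\subsection{The equations}
We use the description of $\sD_s$ by trees~\cite{Le}. A vertex-oriented trivalent tree $X$ with $s+2$ leaves $a$, labeled by $\ell_a\in V$, gives the element $\sum_a\ell_a\otimes X_a$, where $X_a\in\sL(V)$ is $X$ rooted at $a$. These elements span $\sD_s$. The bracket of two trees is the sum of the ways of gluing a leaf of one to a leaf of the other, weighted by the form.

\begin{lemma}\label{lem:lands}
$\Psi(\sD_s)\subset\sK_s$.
\end{lemma}
\begin{proof}
Let $\sum w_k\otimes f_k\in\sD_s$ and $\phi_k=\psi(f_k)$. Then $\phi_k$ is symmetric, and both sides of the second equation of \eqref{K1} equal $f_k^{123}-f_k^1-f_k^2-f_k^3$. Since $\sum[w_k,f_k]=0$, we have
$$
\xi=-\sum_k\bigl([w_k^2,f_k^1]+[w_k^1,f_k^2]\bigr).
$$
Therefore $\xi^{1,23}-\xi^{1,2}-\xi^{1,3}=-\sum_k[w_k^1,f_k^{23}-f_k^2-f_k^3]$, which is the second condition of \eqref{K2}.

For the first condition we may assume that our element is a tree $X$. Replacing the label of a leaf $b$ in $X_a^1$ by $t$ gives $h_{ab}\cdot t$, where $h_{ab}\in T(V)$ is the signed product of the Lie elements branching off the path from $a$ to $b$. Reversing the path reverses the order and changes each sign, so $h_{ba}=S(h_{ab})$. Now $\sum_k[w_k^2,f_k^1]=h\cdot t$ with $h=\sum_{a\neq b}\la\ell_a,\ell_b\ra h_{ab}=-S(h)$. By \eqref{eq:hopf}, $\xi\equiv-(h+S(h))\cdot t=0$ modulo $F^2\fp(2)=[\fn,\fn]$.
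\end{proof}

For $r\geq1$ let $\sK_s^{[r]}\subset V\otimes(\fn/F^{r+1})$ be the space of solutions of \eqref{K1} and \eqref{K2} modulo $F^{r+1}$, and put $\sK_s^{[0]}=0$. Then $\sK_s^{[r]}=\sK_s$ for large $r$.

\begin{lemma}\label{lem:leading}
The kernel of $\sK_s^{[r]}\to\sK_s^{[r-1]}$ is the part of $\Theta_r(V)$ of degree $s+2-2r$.
\end{lemma}
\begin{proof}
For $\phi_k\in\sL_r(T(V))$, the equations modulo $F^{r+1}$ are equations in $\fp^0$. So \eqref{K1} says that $\phi_k\in Z_r(V)$, while $\xi=\sum w_k\circledast\phi_k$ and $[w_k^1,\phi_k^{2,3}]=0$. Thus \eqref{K2} holds if $\xi=0$. Conversely, assume \eqref{K2}. If $r=1$, its first condition says that $\xi=0$. If $r\geq2$, we have $\xi^{1,23}=\xi^{1,2}+\xi^{1,3}$ in the free Lie algebra on $V^1$, $t_{12}$, $t_{13}$. Setting $t_{13}=t_{12}$ gives $2^r\xi=2\xi$, so again $\xi=0$.
\end{proof}

\begin{lemma}\label{lem:freemodule}
Let $V=U\oplus\F y$, and let $N\subset T(V)^{\otimes n}$ be the part of degree one in $y$. Then $\circledast\colon U\otimes N\to N$ is injective.
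\end{lemma}
\begin{proof}
Cutting words at $y$ writes the $T(U)$-module $N$ as a sum of $n$ tensor products of modules. In each of them, the factor immediately to the left of $y$ is the left regular module. Over a Hopf algebra, the tensor product of the regular module with any module is free. So $N$ is free, and the claim follows from the injectivity of $U\otimes T(U)\to T(U)$.
\end{proof}

\section{Graph homology}\label{sec:graph}
We consider graphs with \emph{external} vertices indexed by a finite set $I$, unlabeled \emph{internal} vertices, edges joining distinct vertices, and \emph{hairs} attached to vertices and labeled linearly by $V$. Internal vertices have valence at least $3$, counting hairs. If $I\neq\emptyset$, every component must contain an external vertex. We write a graph as a monomial in anticommuting symbols, $e_{ab}=e_{ba}$ for an edge and $v^a$ for a hair at $a$, up to renaming internal vertices. In particular a graph with a double edge is zero. Let $\cA(I)$ be the span of these graphs.

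A graph with $E$ edges, $H$ hairs and $N$ internal vertices has \emph{degree} $E+H-2N$ and \emph{weight} $2E+H-2N$. Each weight space is finite dimensional. The differential $d=\delta+\gamma$ preserves the weight and lowers the degree by one. Each of its terms creates an edge, which is written at the front of the monomial.
\begin{enumerate}
\item $\delta$ is the sum of the ways to split a vertex. An internal vertex is split along an unordered partition of its edges and hairs into two sets of size at least $2$. At an external vertex, a set of at least $2$ edges and hairs is moved to a new internal vertex. In both cases the two resulting vertices are joined by the new edge.
\item $\gamma$ is the sum, over unordered pairs of hairs at distinct vertices, of the operations $v^aw^bY\mapsto\la v,w\ra e_{ab}Y$.
\end{enumerate}
A term of $d^2$ either has a double edge or cancels the term in which the two new edges are created in the other order. So $d^2=0$.

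Cutting a graph at its external vertices divides it into connected \emph{pieces}. A hair at an external vertex is a piece, and so is an edge between two external vertices. The graphs with one piece span a subcomplex $\cG(I)$, and $\cA(I)$ is the graded symmetric algebra on $\cG(I)$ as a vector space. We write $\cA$ and $\cG$ when $I=\emptyset$. The complex $\cG$ is $\mathsf{GC}_{(g),1}$ of~\cite{FNW,NW}, our degree $j$ being their degree $1-j$.

The \emph{rank} of a piece is $E-N$ if $I\neq\emptyset$, and $E-N+1$ if $I=\emptyset$. It is preserved by $\delta$ and raised by one by $\gamma$. Let $F^n$ denote the subcomplex of rank at least $n$, and $\gr_n=F^n/F^{n+1}$.

Each term of $d$ replaces a nonempty set of pieces by a single piece, so $d$ is a coderivation of $\Sym(\cG(I))$. Consequently $[x,y]=d(xy)$ makes $H_1(\cG(I))$ a Lie algebra. The filtration by the number of pieces has first page $\Sym(H_*(\cG(I)))$, and on $\ext H_1(\cG(I))$ its differential is that of Chevalley and Eilenberg. We record two standard consequences.

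\begin{lemma}\label{lem:pieces}
Let $G\subset\cG(I)$ be a subspace spanned by graphs, such that $A=\Sym^{\geq1}(G)$ is a subcomplex.
\begin{enumerate}
\item Suppose that $H_{\leq0}(A)=0$ in weights $\leq s$ and $H_1(A)=0$ in weights $2,\ldots,s$. Then in weights $\leq s$ we have $H_{\leq0}(G)=0$, and $H_1(G)$ is generated by its weight $1$ part.
\item Suppose that a weight graded space $U\subset G$ of degree $1$ cycles maps isomorphically to $H_*(A)$. Then $H_*(G)=H_1(G)=\sL(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the weight and the long exact sequence of $G\to A\to A/G$. In a given weight, $A/G$ only involves pieces of smaller weight.

In case (1), the first page shows that $H_{\leq1}(A/G)=0$ and that $H_2(A/G)$ is spanned by products $xy$ of degree $1$ cycles. The connecting map sends $xy$ to $[x,y]$, and the claim follows.

In case (2), the first page for $A/G$ is $\ext^{\geq2}\sL(U)$. A free Lie algebra has no homology above degree $1$, so $H_*(A/G)$ is $[\sL(U),\sL(U)]$ placed in degree $2$. Thus $H_*(G)$ lies in degree $1$ and is an extension of $U$ by $[\sL(U),\sL(U)]$, compatibly with the map from $\sL(U)$.
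\end{proof}

\subsection{Graphs with external vertices}
\begin{theorem}\label{thm:external}
For $I\neq\emptyset$, the homology of $\cG(I)$ lies in degree $1$, and $v^i\mapsto v^i$, $t_{ij}\mapsto e_{ij}$ defines an isomorphism of Lie algebras $\fp(I)\cong H_1(\cG(I))$. More generally, for $0\leq a<b\leq\infty$ the homology of $F^a\cG(I)/F^b\cG(I)$ is $F^a\fp(I)/F^b\fp(I)$, placed in degree $1$.
\end{theorem}
\begin{proof}
We have $d(v^iw^j)=\la v,w\ra e_{ij}$ and
$$
d\bigl((v^i+v^j)e_{ij}\bigr)=e_{ic}v^ce_{cj}+e_{jc}v^ce_{ic}=0 .
$$
The same computation applies with an edge to $k$ in place of the hair, and $d(v^ke_{ij})=d(e_{kl}e_{ij})=0$. So the homomorphism is defined.

Fix $i\in I$, let $G$ be spanned by the pieces which meet $i$, and let $U$ be spanned by the $v^i$ and $e_{ij}$. Then $\Sym^{\geq1}(G)=U\oplus A_1\oplus A_2$. Here $A_1$ is spanned by the graphs in which $i$ is univalent and joined to an internal vertex, and $A_2$ by those in which $i$ has valence at least $2$. The spaces $U$, $A_1$ and $A_1\oplus A_2$ are subcomplexes. The component $A_2\to A_1$ of $d$ moves everything at $i$ to a new vertex. It is bijective, the inverse being contraction of the edge at $i$. So $A_1\oplus A_2$ is acyclic, and $H_*(G)=\sL(U)$ by Lemma~\ref{lem:pieces}.

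The relations of $\fp(I)$ show that the subalgebra $\mathfrak f$ generated by the $v^i$ and $t_{ij}$ is an ideal, with quotient $\fp(I\setminus i)$. The composite $\sL(U)\twoheadrightarrow\mathfrak f\to H_1(G)$ is an isomorphism, so both maps are. Since $\cG(I)/G$ is $\cG(I\setminus i)$, or zero if $I=\{i\}$, the first claim follows by induction on $|I|$.

Applied to the zero form, the first claim shows that $\bigoplus_n\gr_n\cG(I)$ has homology $\fp^0(I)$ in degree $1$. Hence all the complexes $F^a/F^b$ have homology in degree $1$ only, and their long exact sequences are short exact. A Lie monomial with $n$ letters $t_{ij}$ is represented by a cycle in $F^n\cG(I)$ whose rank $n$ part represents the same monomial in $\fp^0(I)$. Descending induction on $n$ now gives $H_1(F^n\cG(I))=F^n\fp(I)$. This proves the second claim, and also Proposition~\ref{prop:free}.
\end{proof}

An external vertex $i$ can be doubled, by summing over the ways to reattach its edges and hairs to two vertices $i',i''$. This map $\Delta$ is multiplicative and commutes with $\delta$. It commutes with $\gamma$ except for the terms which glue two hairs that were both at $i$. In particular it is a rank preserving chain map on $\cG(I)$.

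\begin{lemma}\label{lem:double}
For $|I|=1,2$ and in weights at least $3$, the map $\Delta$ induces the doubling homomorphism of section~\ref{sec:braid} on $\fp(I)$.
\end{lemma}
\begin{proof}
The two maps agree on generators. The map $\Delta$ preserves the bracket of two homogeneous classes unless both have weight $1$, when the error is a multiple of $t_{i'i''}$. This element commutes with itself and with the image of the doubling homomorphism, so the error disappears from all longer brackets.
\end{proof}

\subsection{Rooted graphs}
We now work in a fixed weight at least $3$, so that every piece has an internal vertex. Let $\cR\subset\cG(1)$ be the subcomplex in which the external vertex is univalent. Then $\cR/F^1=\cG(1)/F^1$, so $H_1(\cR/F^1)$ is the corresponding weight space of $\sL(V)$.

\begin{proposition}\label{prop:rooted}
For $1\leq a<b\leq\infty$, the group $H_0(F^a\cR/F^b\cR)$ is isomorphic to the space of $\phi\in F^a\fp(2)/F^b\fp(2)$ which satisfy \eqref{K1} modulo $F^b$. The isomorphisms are natural in $a$, $b$ and $V$, and they identify the connecting map $H_1(\cR/F^1)\to H_0(F^1\cR)$ with $\psi$.
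\end{proposition}
\begin{proof}
Doubling vertices and adding isolated external vertices give a cobar complex $\cG(1)\to\cG(2)\to\cdots$, whose first two maps are, up to sign,
$$
\beta(Y)=Y^{12}-Y^1-Y^2,\qquad \beta(Y)=Y^{12,3}+Y^{1,2}-Y^{1,23}-Y^{2,3}.
$$
As a vector space $\cG(k)=\bigoplus_{p\geq1}M_p\otimes_{\sym p}(\F^k)^{\otimes p}$, where $M_p$ is spanned by connected graphs with $p$ numbered loose edges. For fixed $p$, the spaces $(\F^k)^{\otimes p}$ form the multilinear part of the cobar complex of the polynomial coalgebra on $p$ generators.

The first Eulerian idempotents $\epsilon_k\in\mathbb Q[\sym k]$ cut out the Harrison subcomplex; here $\epsilon_1=1$ and $\epsilon_2$ is the symmetrizer. The Harrison cohomology of a polynomial coalgebra is its space of generators, in position $k=1$ (see~\cite[\S4.5]{Lo}). So we get an exact sequence of complexes
$$
0\to\cR\to\cG(1)\to\epsilon_2\cG(2)\to\epsilon_3\cG(3)\to\cdots .
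$$
Its maps preserve rank, so it stays exact on passing to $F^a/F^b$. Let $P_k=\epsilon_k(F^a\cG(k)/F^b\cG(k))$, and let $Q_k\subset P_k$ be the kernel of $\beta$, so that $0\to Q_k\to P_k\to Q_{k+1}\to0$ is exact.

By Theorem~\ref{thm:external}, $P_k$ has homology in degree $1$ only. For $j\geq2$ this gives $H_j(Q_k)\cong H_{j+1}(Q_{k+1})\cong\cdots$, and these groups vanish because the degree is at most the weight. Hence $H_1(Q_k)\to H_1(P_k)$ is injective for all $k$, and $H_1(Q_2)$ is the kernel of $H_1(P_2)\to H_1(P_3)$. By Lemma~\ref{lem:double} this is the space of solutions of \eqref{K1}. Finally $P_1$ is acyclic, since $F^1\fp(1)=0$. So the connecting map $H_1(Q_2)\to H_0(Q_1)=H_0(F^a\cR/F^b\cR)$ is an isomorphism. We use its negative.

Represent $f\in\sL(V)$ by a cycle $Y_0+Y_1\in\cG(1)$, with $Y_0\in\cR$ of rank $0$ and $Y_1\in F^1$. Then $\psi(f)$ is represented by $\beta(Y_0+Y_1)=\beta Y_1$. Our isomorphism sends this class to $-[dY_1]=[dY_0]$, which proves the last claim.
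\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}
In this section $V$ is symplectic of dimension $2g$. For $g\geq3s$ the conclusion of the following theorem about $\cG$ is in~\cite{FNW}, where the vanishing of $H_{\leq0}(\cG)$ is also obtained for $g\geq s+2$. Our proof does not use these results.

\begin{theorem}\label{thm:vanishing}
Let $g\geq5$ and $2\leq s\leq4g-3$. Then $H_{\leq1}(\cA)=0$ in weight $s$. Consequently, in weight $s$ we have $H_{\leq0}(\cG)=0$, and $H_1(\cG)$ is spanned by iterated brackets of elements of weight $1$.
\end{theorem}

The weight $1$ part of $\cA$ is $\ext^3V$ in degree $1$, so the second claim follows from the first by Lemma~\ref{lem:pieces}. We reduce the first claim to a statement about partitions. Write $\ell(\mu)$ for the number of nonzero parts of $\mu$.

\begin{lemma}\label{lem:kostant}
Suppose that $H_{s-i}(\cA)\neq0$ in weight $s\geq 1$. Then there is a partition $\mu=(\mu_1\geq\cdots\geq\mu_N\geq0)$ with the following properties.
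\begin{enumerate}
\item The integers $x_j=\mu_j-g-j$ have distinct absolute values in $\{1,\ldots,g+N\}$, and $i$ is the number of pairs $j\leq k$ with $x_j+x_k>0$.
\item $|\mu|\leq3s$ and $\mu_1+2\ell(\mu)\leq3s+3$.
\end{enumerate}
\end{lemma}
\begin{proof}
A graph of weight $s$ and degree $s-i$ has $i$ edges. Filtering by the number of vertices, we get a nonzero class for $\gamma$ with $i$ edges and some number $N\leq s$ of vertices. Let $W=\F^N$, and consider
$$
B=\ext(V\otimes W)\otimes\ext(e_{ab}:a<b),\qquad\gamma=\sum_{a<b}e_{ab}\iota_{ab},
$$
where $\iota_{ab}$ is the sum of the contractions of pairs of hairs lying at $a$ and $b$. Our complex is obtained from $B$ by taking the part with all valences at least $3$ and total valence $s+2N$, and then taking $\sym N$-coinvariants.

To get an action of $\GL(W)$, we allow loops and add even variables which cancel them:
$$
\widetilde B=\F[u_1,\ldots,u_N]\otimes\ext(V\otimes W)\otimes\ext(e_{ab}:a\leq b),\qquad
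\widetilde\gamma=\sum_{a\leq b}e_{ab}\iota_{ab}+\sum_ae_{aa}\frac{\partial}{\partial u_a}.
$$
Both $e_{aa}$ and $u_a$ add $2$ to the valence of $a$, but only $e_{aa}$ counts as an edge. Setting $u_a=e_{aa}=0$ gives a quasi-isomorphism $\widetilde B\to B$, as one sees by filtering by the number of hairs. It respects valences and the action of $\sym N$. Now filter $\widetilde B$ by the degree in the $u_a$. The first page is
\begin{equation}\label{eq:page}
\F[u_1,\ldots,u_N]\otimes H^*\bigl(\mathfrak u;\ext(V\otimes W)\bigr),
\end{equation}
where $\mathfrak u\cong\Sym^2W^*$ is the abelian Lie algebra spanned by the $\iota_{ab}$. So some $\GL(W)$-constituent $\SF\mu(W)$ of $H^i$ still contributes to \eqref{eq:page} after we restrict the valences and take coinvariants. We claim that this $\mu$ works.

(1) By skew Howe duality~\cite{Ho}, $\ext(V\otimes W)$ is a module over $\mathfrak{sp}_{2N}=\mathfrak u\oplus\mathfrak{gl}_N\oplus\mathfrak u^*$. The weights of this $\mathfrak{gl}_N$ are those of $\GL(W)$ minus $(g,\ldots,g)$, so their coordinates lie in $[-g,g]$. Take as positive roots the $\varepsilon_j-\varepsilon_k$ with $j<k$, and the roots $-\varepsilon_j-\varepsilon_k$, $j\leq k$, of $\mathfrak u$. Their half sum is $\rho=(-1,\ldots,-N)$.

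Kostant's theorem~\cite{Ko} says that each highest weight of $\mathfrak{gl}_N$ in $H^i$ has the form $w(\Lambda+\rho)-\rho$, where $\Lambda$ is a highest weight of the coefficient module and $w$ is a signed permutation of length $i$. Thus $x=w(\Lambda+\rho)$. This vector is regular, with coordinates of absolute value at most $g+N$. The length of $w$ is the number of positive roots which pair negatively with $x$. This gives (1).

(2) We have $|\mu|\leq s+2N\leq3s$. Let $E$ be a vector space of large dimension. By the Cauchy formula $\Sym(E)^{\otimes N}=\bigoplus_\nu\SF\nu(E)\otimes\SF\nu(W)$, the choice of $\mu$ means that $\SF\mu(E)$ occurs in the weight $s$ part of
$$
\Sym\Bigl(\bigoplus_{2j+p\geq3}u^j\Sym^pE\Bigr),
$$
where the indicated summand has weight $2j+p-2$. Write $E=\F y\oplus E'$. Then $\SF\mu(E)$ contains $y^{\mu_1}\otimes\SF{(\mu_2,\mu_3,\ldots)}(E')$. So this module occurs in a tensor product of factors
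$$
\Sym^{c}(u^jy^p\Sym^qE'),\qquad c\geq1,
$$
with distinct triples $(j,p,q)$, with weights $\omega=2j+p+q-2\geq1$, and with $\sum c\,\omega=s$.

Let $R$ be the largest number of rows of a $\GL(E')$-constituent of such a factor. Then $R\leq c$ always, $R\leq1$ if $q=1$, and $R=0$ if $q=0$. If $q=0$, then $p\leq\omega+2\leq3\omega$. If $q\geq1$, then $p+2=\omega+4-q-2j\leq3\omega$, unless $(j,p,q)=(0,2,1)$. So $cp+2R\leq3c\omega$ for every factor but that one, for which $cp+2R\leq2c+2\leq3c\omega+1$. The number of rows is subadditive in tensor products. Summing over the factors gives $\mu_1+2(\ell(\mu)-1)\leq3s+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Suppose that $\mu$ is as in Lemma~\ref{lem:kostant} with $i\geq s-1\geq1$. Put $h=|\mu|-2i$. Then
\begin{equation}\label{eq:upper}
h\leq s+2\leq i+3 .
\end{equation}
Let $x_1>\cdots>x_r$ be the positive coordinates of $x$; note that $r\geq1$. For $j\leq r$ put
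$$
i_j=\#\{k\geq j:x_j+x_k>0\}=\#\{k:|x_k|\leq x_j\}.
$$
Then $i_1>\cdots>i_r\geq1$ and $i=\sum i_j$. Let $q_1<\cdots<q_g$ be the elements of $\{1,\ldots,g+N\}$ which are not among the $|x_k|$. Then $c_l=q_l-l$ is the number of $k$ with $|x_k|<q_l$. Hence $q_l<x_j$ if and only if $c_l<i_j$, and so
\begin{equation}\label{eq:xj}
x_j=i_j+\#\{l:c_l<i_j\}.
\end{equation}
From $|\mu|=\sum_kx_k+gN+\binom{N+1}2$ and $\sum_k|x_k|+\sum_lq_l=\binom{g+N+1}2$ we get $|\mu|=2\sum_{j\leq r}x_j+\sum_lc_l$. Together with \eqref{eq:xj} this gives
$$
h=\sum_{l=1}^gf(c_l),\qquad\text{where }f(c)=c+2\,\#\{j\leq r:i_j>c\}.
$$
The $i_j$ are distinct, so $f(c)\geq r$ for all integers $c\geq0$. There are three cases.

\emph{Case 1: $r\geq2$, $i_1\geq4$ and $i_2\geq2$.} Checking $c=0,1,2,3$ shows that $f(c)\geq4$ for all $c$. So $s+2\geq h\geq4g$, contrary to hypothesis.

\emph{Case 2: $r\geq2$ and $i_1\leq3$.} Then $i\leq6$, so $2g\leq h\leq9$ by \eqref{eq:upper}. This contradicts $g\geq5$.

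\emph{Case 3: $r=1$, or $r=2$ and $i_2=1$.} Then $i=i_1+r-1$, so $s\leq i_1+2$. If some $c_l\geq i_1$, then $i_1+(g-1)r\leq h\leq i_1+r+2$, which is impossible for $g\geq5$. So \eqref{eq:xj} gives $x_1=i_1+g$, that is, $\mu_1=i_1+2g+1$.

Moreover $\ell(\mu)\geq i_1$. Indeed, if $\mu_k=0$, then $|x_k|,\ldots,|x_N|$ are all the integers from $g+k$ to $g+N$. This forces $x_1<|x_k|$, and so $k>i_1$. Now Lemma~\ref{lem:kostant}(2) gives
$$
3i_1+2g+1\leq3s+3\leq3i_1+9,
$$
which again contradicts $g\geq5$.
\end{proof}

\section{Application to the Johnson cokernel}
Let $V$ be symplectic and fix $s\geq2$. In this section $\cG$ is taken in weight $s$ and $\cR$ in weight $s+1$. A rank $n$ graph in $\cG$ has $s+2-2n$ hairs.

Define $\partial\colon\cG\to V\otimes\cR$ as the sum over hairs of the operations $w^aY\mapsto w\otimes e_{1a}Y$. A univalent external vertex cannot be split, so $\partial$ is a chain map. It preserves rank.

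\begin{lemma}\label{lem:partial}\
\begin{enumerate}
\item $\partial$ is injective on $H_j(\gr_n\cG)$ for $j\geq-1$.
\item $H_0(\cG/F^1)=0$, and $\partial$ identifies $H_1(\cG/F^1)$ with $\sD_s$. The resulting maps $H_1(\cG)\to\sD_s$, taken over all weights $s\geq1$, form a homomorphism of Lie algebras.
\item The composite $\sD_s\to H_0(F^1\cG)\overset{\partial}{\to}V\otimes H_0(F^1\cR)\subset V\otimes\fn$ is $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Turning the root back into a hair commutes with $\delta$, and its composite with $\partial$ multiplies a graph by its number of hairs. This proves (1) unless there are no hairs. In that case $\gr_n\cG$ is the $n$-loop part of Kontsevich's complex $\mathsf{GC}_2$, our degree $j$ being the cohomological degree $2N-2-E=-j-2$. Willwacher proved that $H^k(\mathsf{GC}_2)=0$ for $k<0$~\cite[Theorem 1.1]{W}. So the homology vanishes for $j\geq-1$.

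(2) A tree has degree at least $1$, with equality when it is trivalent. For a Lie monomial $y$ and a vertex $c$, define an odd monomial $y(c)$ by $v(c)=v^c$ and $[y,z](c)=e_{cc'}y(c')z(c')$, where $c'$ is a new vertex. Then $y(1)$ represents $y$ in $H_1(\cR/F^1)$.

To a vertex-oriented tree $X$ with branches $x,y,z$ at a vertex $c$ we assign $x(c)y(c)z(c)$. This is cyclically symmetric. It is independent of $c$ because $x(c)y(c)[z,z'](c)=[x,y](c')z(c')z'(c')$. Its image under $\partial$ is $\sum_a\ell_a\otimes X_a$. So the image of $H_1(\cG/F^1)$ is $\sD_s$, and injectivity was shown in (1). Modulo $F^1$, the bracket $d(XY)$ glues a hair of $X$ to a hair of $Y$, which is the bracket of trees.

(3) This follows from Proposition~\ref{prop:rooted} and the naturality of connecting maps.
\end{proof}

\begin{lemma}\label{lem:natural}
Let $M$ and $P$ be functors on the category of symplectic vector spaces and symplectic embeddings. Suppose that $P$ has a finite filtration whose quotients are homogeneous polynomial functors of degree at least $m$. Suppose that for large $g$ the module $M(V)$ is a sum of modules $[\lambda]_{\SP}$ with $|\lambda|<m$. Then every natural transformation $M\to P$ is zero.
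\end{lemma}
\begin{proof}
We may assume that $P(V)=V^{\otimes p}$ with $p\geq m$. Given $V$, let $V'=V\oplus\overline V\oplus V''$, where $\overline V$ is $V$ with the opposite form and $V''$ has large genus. The space $V'^{\otimes p}$ is the direct sum of the traceless tensors, whose constituents have $|\lambda|=p$, and the span of the tensors containing the symplectic element $\omega'\in V'^{\otimes2}$ in some two positions~\cite[\S17.3]{FH}. The image of $M(V')$ lies in the second summand.

The linear map $\pi\colon V'\to V$, $\pi(v,\bar v,v'')=v+\bar v$, satisfies $\pi^{\otimes2}\omega'=0$. So $\pi^{\otimes p}$ kills the second summand, while it is the identity on $V^{\otimes p}$. By naturality the image of $M(V)$ lies in both, so it is zero.
\end{proof}

\begin{theorem}\label{thm:K}
For all $g\geq1$ and $r\geq1$, the map $\partial$ induces an isomorphism from $M_r=H_0(F^1\cG/F^{r+1}\cG)$ to $\sK_s^{[r]}$, and an isomorphism from $H_0(\gr_r\cG)$ to the part of $\Theta_r(V)$ of degree $m=s+2-2r$.
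\end{theorem}
\begin{proof}
We first show that $\partial M_r\subset\sK_s^{[r]}$. By Proposition~\ref{prop:rooted}, the elements of $\partial M_r$ satisfy \eqref{K1} modulo $F^{r+1}$. Their failure to satisfy \eqref{K2} is a natural map from $M_r$ to the weight $s+2$ part of $\fn/F^2\oplus\fp(3)/F^{r+1}$. This target is filtered by homogeneous polynomial functors of degree at least $m$. By Lemmas~\ref{lem:lands} and~\ref{lem:partial}, the map vanishes on the image of $\sD_s$, so it factors through the cokernel $H_0(\cG/F^{r+1})$ of $\sD_s\to M_r$.

For large $g$ we have $H_0(\cG)=0$ by Theorem~\ref{thm:vanishing}, so this cokernel embeds in $H_{-1}(F^{r+1}\cG)$. Graphs in $F^{r+1}\cG$ have fewer than $m$ hairs. By Lemma~\ref{lem:natural} the map is zero for every $g$, as required.

Next we prove the second isomorphism. By the first step and Lemmas~\ref{lem:leading} and~\ref{lem:partial}, $\partial$ embeds $H_0(\gr_r\cG)$ in the degree $m$ part of $\Theta_r(V)$. That part is zero if $m\leq0$, so let $m\geq1$. The embedding is a map of homogeneous polynomial functors of degree $m$ which does not involve the form. It therefore suffices to check surjectivity on the parts that are multilinear in independent vectors $w_1,\ldots,w_m$.

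Let $\sum_{k=1}^mw_k\otimes\phi_k$ be a multilinear element of $\Theta_r(V)$. Turning the hair $w_m$ into a root is an isomorphism from the multilinear part of $\gr_r\cG$ to the part of $\gr_r\cR$ which is multilinear in $w_1,\ldots,w_{m-1}$. So after subtracting an element of the image of $\partial$ we may assume that $\phi_m=0$. Then $\sum_{k<m}w_k\circledast\phi_k=0$, and Lemma~\ref{lem:freemodule} with $y=w_m$ shows that every $\phi_k$ is zero.

Finally we prove the first isomorphism by induction on $r$, starting with $M_0=0$. There is an exact sequence
$$
H_0(\gr_r\cG)\to M_r\to M_{r-1}\to H_{-1}(\gr_r\cG),
$$
which $\partial$ maps to the corresponding sequence for $V\otimes\cR$. An element of $M_r$ killed by $\partial$ comes from $H_0(\gr_r\cG)$ by induction, and so is zero by the second isomorphism.

Let $\Phi\in\sK_s^{[r]}$. Its reduction modulo $F^r$ is $\partial z$ for some $z\in M_{r-1}$. Since $\partial z$ lifts to $\Phi\in V\otimes H_0(F^1\cR/F^{r+1}\cR)$, its image in $V\otimes H_{-1}(\gr_r\cR)$ is zero. By Lemma~\ref{lem:partial}(1) the image of $z$ in $H_{-1}(\gr_r\cG)$ is zero, so $z$ lifts to some $z'\in M_r$. Now $\Phi-\partial z'$ lies in $\Theta_r(V)$ by Lemma~\ref{lem:leading}, and hence in the image of $\partial$.
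\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:partial} and Theorem~\ref{thm:K} with $r$ large, the long exact sequence of $F^1\cG\subset\cG$ reads
$$
H_1(\cG)\longrightarrow\sD_s\overset{\Psi}{\longrightarrow}\sK_s\longrightarrow H_0(\cG)\longrightarrow0
$$
in every genus. In the stated range, Theorem~\ref{thm:vanishing} shows that $H_0(\cG)=0$ and that the image of $H_1(\cG)$ is $\fm_s$. By Hain's theorem $\fm_s=\tau\sJ_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $m=s+2-2n$. By Lemma~\ref{lem:leading}, $\Psi_n$ maps $\sC_s^{(n)}$ to $\Theta_n(V)$, and the kernel is $\sC_s^{(n+1)}$ by definition. Consider a submodule $[\lambda]_{\SP}\subset\Theta_n(V)$ of degree $m$ with $|\lambda|=m$. By Theorem~\ref{thm:K} and semisimplicity, it lifts to a copy of $[\lambda]_{\SP}$ consisting of $\delta$-cycles of rank $n$ in $\cG$. The map $\gamma$ kills this copy, because it takes values in graphs with $m-2$ hairs. So we have cycles in $F^n\cG$. Their classes in $H_0(F^1\cG)\cong\sC_s$ lie in $\sC_s^{(n)}$, and $\Psi_n$ maps them onto the given submodule. This proves (1).

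Let $M(V)$ be the common kernel of $\Psi_1,\ldots,\Psi_{n-1}$ on $\sD_s/\fm_s$. For large $g$, Theorem~\ref{thm:main} embeds $M(V)$ in $V\otimes F^n\fp(2)$, so its constituents have $|\lambda|\leq m$. An invariant of rank less than $n$ vanishes on $\fm_s$ in every genus by naturality, and its target has degree at least $m+2$. So (2) follows from Lemma~\ref{lem:natural}.
\end{proof}

\begin{remark}
The $n$-loop trace of~\cite{NW} is the connecting map $H_1(\cG/F^n)\to H_0(\gr_n\cG)$. Lemma~\ref{lem:partial} and Theorem~\ref{thm:K} identify it with the restriction of $\Psi_n$ to the common kernel of $\Psi_1,\ldots,\Psi_{n-1}$. So Theorem~\ref{thm:families} shows that none of these traces is stably zero.
\end{remark}

\section{Some computations in arbitrary rank}\label{sec:computations}
We now solve \eqref{K1} for a one-dimensional space $\F x$, on which the form is zero. Let $Z=\bigoplus_nZ_n(\F x)$. For $\phi\in\fp^0(2)$ put $\widehat\phi=\phi^{12,3}+\phi^{1,2}$. An element $\phi\in\fn$ lies in $Z$ if and only if $\phi$ is $\sym2$-invariant and $\widehat\phi$ is $\sym3$-invariant.

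For example, let $\sigma_a=x^a\cdot t$ with $a$ even. It is symmetric by \eqref{eq:hopf}. It is linear in $t$, so $\sigma_a^{1,23}=\sigma_a^{1,2}+\sigma_a^{1,3}$, and by symmetry $\widehat{\sigma_a}=\sigma_a^{1,2}+\sigma_a^{1,3}+\sigma_a^{2,3}$. So $\sigma_a\in Z_1(\F x)$.

Further solutions come from the linearized Ihara bracket, familiar from the theory of depth-graded multiple zeta values~\cite{Br}. (In depth two, a relation between that theory and two-loop graphs was established by Felder~\cite{F1}.) The element $x^1+x^2$ is central in $\fp^0(2)$. So for $\phi\in Z$ there is a derivation $D_\phi$ of $\fp^0(2)$ with $D_\phi x^i=[\phi,x^i]$ and $D_\phi t=0$. Put
$$
\{\phi,\chi\}=D_\phi\chi-D_\chi\phi-[\phi,\chi].
$$

\begin{lemma}\label{lem:ihara}
If $\phi,\chi\in Z$, then $\{\phi,\chi\}\in Z$.
\end{lemma}
\begin{proof}
We claim that $D_\phi x^i=[\widehat\phi,x^i]$, $D_\phi t_{ij}=0$ defines an $\sym3$-equivariant derivation of $\fp^0(3)$. It clearly respects the relations involving only the $x^i$ or only the $t_{ij}$. Since $\phi^{1,2}$ commutes with $x^{12}$ and $x^3$, we have
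$$
D_\phi x^{12}=[\phi,x^1]^{12,3},\qquad D_\phi x^3=[\phi,x^2]^{12,3}.
$$
Both commute with $t_{12}$, and the remaining relations follow by symmetry.

For $y\in\fp^0(2)$ we have
$$
D_\phi(y^{12,3})=(D_\phi y)^{12,3},\qquad D_\phi(y^{1,2})=(D_\phi y)^{1,2}+[\phi^{12,3},y^{1,2}],
$$
as one checks on $x^1$, $x^2$ and $t$. Hence $D_\phi\widehat\chi=\widehat{D_\phi\chi}+[\phi^{12,3},\chi^{1,2}]$. We also have
$$
[\widehat\phi,\widehat\chi]=\widehat{[\phi,\chi]}+[\phi^{12,3},\chi^{1,2}]-[\chi^{12,3},\phi^{1,2}].
$$
So $\widehat{\{\phi,\chi\}}=D_\phi\widehat\chi-D_\chi\widehat\phi-[\widehat\phi,\widehat\chi]$, which is $\sym3$-invariant. It is clear that $\{\phi,\chi\}$ is $\sym2$-invariant.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Let $a\geq4$ be even, and put $\chi_1=\sigma_a$ and $\chi_{n+1}=\{\sigma_2,\chi_n\}$. Then $\chi_n\neq0$ for all $n$.
\end{lemma}
\begin{proof}
We compute in the free associative algebra on $x=x^1$ and $t$, and encode the word $x^{a_0}tx^{a_1}\cdots tx^{a_n}$ by the monomial $y_0^{a_0}\cdots y_n^{a_n}$. Let $f_n$ be the homogeneous polynomial encoding $\chi_n$, so that $f_1=(y_0-y_1)^a$.

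The derivation $E_\phi=\ad(\phi)-D_\phi$ kills $x$ and sends $t$ to $[\phi,t]$. We have $\{\phi,\chi\}=[\phi,\chi]-E_\phi\chi+E_\chi\phi$. For $\phi=\sigma_2$ this gives
\begin{equation}\label{eq:recursion}
f_{n+1}=\sum_{i=0}^{n+1}\bigl((y_i-y_{i+1})^2-(y_{i-1}-y_i)^2\bigr)\,f_n(y_0,\ldots,\widehat{y_i},\ldots,y_{n+1}),
\end{equation}
with indices modulo $n+2$ and the hat denoting omission. Here $-E_\phi\chi$ gives the terms with $1\leq i\leq n$, and $[\phi,\chi]+E_\chi\phi$ gives the other two.

Suppose that $f_n\neq0$ has leading term $y_0^kc_n(y_1,\ldots,y_n)$ as a polynomial in $y_0$. By \eqref{eq:recursion}, $f_{n+1}$ has degree at most $k+2$ in $y_0$, and the coefficient of $y_0^{k+2}$ is
$$
c_n(y_1,\ldots,y_n)-c_n(y_2,\ldots,y_{n+1}).
$$
This vanishes only if $c_n$ is constant. So if $c_n$ has positive degree, then $f_{n+1}\neq0$ and $c_{n+1}$ has the same degree.

It remains to start the induction at $n=2$. We have $f_2(0,1,3)=3^{a+1}-2^{a+3}+5>0$, so $f_2\neq0$. Since $c_1=1$, the coefficient of $y_0^{a+2}$ in $f_2$ is zero. As $f_2$ is homogeneous of degree $a+2$, it follows that $c_2$ has positive degree.
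\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Let $a=m-2n+1$, which is even and at least $4$, and let $x\in V$ be a highest weight vector. By Lemmas~\ref{lem:ihara} and~\ref{lem:nonzero}, $\chi_n$ is a nonzero element of $Z_n(\F x)\subset Z_n(V)$, of degree $a+2(n-1)=m-1$ in $x$. We have $x\circledast\chi_n=0$ because $T(\F x)$ is commutative. So $x\otimes\chi_n\in\Theta_n(V)$, and this vector generates $[m]_{\GL}$. The remaining statements follow from Theorem~\ref{thm:rank}.
\end{proof}

\begin{corollary}\label{cor:missed}
For odd $m\geq7$ and large $g$, there is a copy of $[m]_{\SP}$ in $\sC_{m+2}$ which is killed by the Enomoto--Satoh trace and by the invariants of~\cite{CK} for all $n\geq2$.
\end{corollary}
\begin{proof}
Take a copy of $[m]_{\SP}$ in $\sC^{(2)}_{m+2}$. Invariants of rank $1$ kill it by Theorem~\ref{thm:rank}. Invariants of rank at least $3$ kill it because their targets have degree less than $m$. In rank $2$ the target is the degree $m$ part of $H^1(\Out(F_2);\overline{T(V)^{\otimes2}})$. There the multiplicity of $[m]_{\SP}$ equals that of $[m]_{\GL}$, which is found by replacing $V$ with a line. This gives $H^1(\GL_2(\Z);\Sym^m(\F^2))$, which is zero because the central element $-\mathrm{Id}$ acts by $-1$.
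\end{proof}

The last corollary contrasts with the vanishing theorem of Church, Farb and Putman~\cite{CFP} for at most one marked point.

\begin{corollary}\label{cor:moduli}
For $n\geq1$ and $m\geq2n+3$ we have $H^{4n-4+m}(\mathcal M_{n,m};\mathbb Q)\neq0$.
\end{corollary}
\begin{proof}
Take $\F=\mathbb Q$. The polynomial functor $Z_n$ is nonzero in degree $2n+2$, so its multilinear part in that degree is nonzero. The map $\phi\mapsto w\circledast\phi$ preserves $Z_n$, since $\widehat{[w^{12},\phi]}=[w^{123},\widehat\phi]$ in $\fp^0(3)$. For a new letter $w$ it is injective on multilinear elements, by Lemma~\ref{lem:freemodule}. So the multilinear part of $Z_n$ is nonzero in degree $m-1$. By Proposition~\ref{prop:rooted}, treating the root as a hair, the multilinear part of $H_0(\gr_n\cG)$ with $m$ hairs is nonzero.

By the theorem of Chan, Galatius and Payne~\cite{CGP} (see also~\cite[\S3.3]{NW}), the homology of the multilinear part of $\gr_n\cG$ at graphs with $k$ edges is $W_0H_c^k(\mathcal M_{n,m};\mathbb Q)$. Degree $0$ corresponds to $k=2n-2+m$. Poincar\'e duality in real dimension $6n-6+2m$ completes the proof.
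\end{proof}

\end{document}
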